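\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\title[Dimension thresholds for affine quermassintegrals]
{Dimension thresholds for the monotonicity of affine quermassintegrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lutwak conjectured in 1988 that the normalized affine quermassintegrals of a
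convex body in $\R^n$ satisfy
\[
        I_{m,-n}(K)^{1/m}\ge I_{k,-n}(K)^{1/k},\qquad 1\le m<k\le n .
\]
Milman and Yehudayoff settled the case $k=n$. Chen, Li and Wang recently found
counterexamples for $n>(m+2)(k+2)-2$, and proved the case $(m,k)=(1,2)$ in
dimensions three and four.

We show that their range of counterexamples is optimal for exactly one pair
$(m,k)$. For every $(m,k)\ne(1,2)$ the inequality already fails at
$n=(m+2)(k+2)-2$, and for all but finitely many pairs it fails whenever
$n\ge\frac{19}{20}(m+2)(k+2)$.

For the remaining pair we give a complete answer: the inequality
$I_{1,-n}\ge I_{2,-n}^{1/2}$ holds for all convex bodies in $\R^n$ if and only
if $n\le10$. For $3\le n\le 10$, equality characterizes ellipsoids.
\end{abstract}

\maketitle

\section{Introduction}

Write $G_{n,k}$ for the Grassmannian of $k$-dimensional subspaces of $\R^n$,
$dF$ for its invariant probability measure, and $P_F$ for the orthogonal
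projection onto $F$. Given a convex body $K\subset\R^n$ and a ball $B_K$ of the
same volume, put
\[
    I_{k,p}(K)=\left(
      \frac{\int_{G_{n,k}}\vol_k(P_FK)^p\,dF}
           {\int_{G_{n,k}}\vol_k(P_FB_K)^p\,dF}\right)^{1/p},\qquad p\ne0 .
\]

For $p=1$ these are normalized intrinsic volumes, and the Alexandrov--Fenchel
inequalities say that $I_{k,1}^{1/k}$ decreases with $k$ \cite{Schneider}. For
$p=-n$ they are normalized versions of Lutwak's affine quermassintegrals
\cite{Lutwak1984}, whose affine invariance is due to Grinberg \cite{Grinberg}.
Lutwak \cite{Lutwak1988} conjectured that the monotonicity survives at $p=-n$;
see also \cite[Problem 9.5]{Gardner}. Milman and Yehudayoff
\cite[Conjecture 1.6]{MY} asked more generally whether
\begin{equation}\label{eq:conj}
    I_{m,p}(K)^{1/m}\ge I_{k,p}(K)^{1/k},\qquad 1\le m<k\le n,\quad -n\le p<0,
\end{equation}
and proved it for $k\ge-p$ \cite[Theorem 1.7]{MY}. At $p=-n$ their theorem
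covers $k=n$, and it contains the symmetric Blaschke--Santal\'o inequality and
Petty's projection inequality.

The work closest to ours is that of Chen, Li and Wang \cite{CLW}. By computing
a second variation at the ball, they disproved \eqref{eq:conj} at $p=-n$ for
$k\le n-1$ and $n>(m+2)(k+2)-2$. They also proved it at $p=-n$ for
$(m,k,n)=(1,2,3)$ and $(1,2,4)$. To our knowledge, no other endpoint case with
$k<n$ has been decided. In particular, it was not known for any pair $(m,k)$
whether $(m+2)(k+2)-2$ is the true threshold. We answer this question for every
pair. The first theorem enlarges the range of counterexamples.

\begin{theorem}\label{thm:main}
There is a finite set $\mathcal X$ of pairs of integers with the following
property. Let $1\le m<k\le n-1$, and assume one of the conditions
\begin{enumerate}[label=\textup{(\roman*)}]
\item $n\ge(m+2)(k+2)-2$ and $(m,k,n)\ne(1,2,10)$;
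\item $n\ge\frac{19}{20}(m+2)(k+2)$ and $(m,k)\notin\mathcal X$.
\end{enumerate}
Then some origin-symmetric $C^2_+$ convex body $K\subset\R^n$ satisfies
\begin{equation}\label{eq:reverse}
        I_{m,-n}(K)^{1/m}<I_{k,-n}(K)^{1/k}.
\end{equation}
\end{theorem}

Thus the second variation does not give the right threshold even
asymptotically. The second theorem shows that the exception in (i) is genuine.

\begin{theorem}\label{thm:ten}
Let $n\ge3$ and $-\min\{n,10\}\le p\le-2$. Every convex body $K\subset\R^n$
satisfies
\begin{equation}\label{eq:first}
        I_{1,p}(K)\ge I_{2,p}(K)^{1/2}.
\end{equation}
Equality holds exactly for ellipsoids if $p=-n$, and exactly for balls if
$p>-n$. In particular, $I_{1,-n}\ge I_{2,-n}^{1/2}$ holds for all convex bodies
in $\R^n$ if and only if $n\le10$.
\end{theorem}

The range $-2\le p<0$ is covered by \cite{MY}. Hence the case $(m,k)=(1,2)$ of
\eqref{eq:conj} holds for all admissible $p$ when $n\le10$, and for all
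admissible $p\ge-10$ in every dimension. We do not make the set $\mathcal X$
explicit, and we do not claim that $19/20$ is optimal. For $(m,k)\ne(1,2)$ the
exact threshold remains unknown.

As in \cite{CLW}, we deduce \eqref{eq:first} from a planar bound for the $q$-th
moment of a determinant, where $q=-p-2$. The cases $q=1,2$ were obtained there
from the Blaschke--Santal\'o inequality and from Ball's quadratic version of
it. We need all $q\le8$, and we use a different method. In the Banach--Mazur
position, a support function crosses each of its intermediate levels at least
four times per half-turn. It can therefore be rearranged into a function with
the symmetries of a square, and the problem becomes a single inequality on the
circle. For a non-constant extremal of that inequality, a maximum principle
gives a concavity property, which contradicts an identity of Pohozaev type. The
Euler--Lagrange equation is a non-local relative of the equations classified by
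Andrews \cite{Andrews}, but we do not use his classification.

For Theorem \ref{thm:main}(i) we keep the perturbation of \cite{CLW} and expand
one order further. In the critical dimension the quadratic term vanishes, and
the cubic term turns out to be a non-zero multiple of $n-10$. Part (ii) needs
bodies that are not infinitesimal perturbations of the ball. We use an
intersection of two ellipsoids when $m$ stays bounded, and a body of revolution
when $m\to\infty$.

Section \ref{sec:pre} contains notation and a rearrangement lemma. The cubic
term is computed in Section \ref{sec:third}, the two families are analyzed in
Section \ref{sec:families}, and Theorem \ref{thm:main} is proved in Section
\ref{sec:proof}. Section \ref{sec:ten} is devoted to Theorem \ref{thm:ten}. In
Section \ref{sec:codim} we add the endpoint cases $m=1$, $k\in\{n-2,n-1\}$ in
all dimensions.

\section{Preliminaries}\label{sec:pre}

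Spheres, Grassmannians and the circle $\T=\R/2\pi\mathbb Z$ carry their
invariant probability measures. Integrals over intervals, written with $d\psi$,
are ordinary Lebesgue integrals. Let $B$ be the unit ball of $\R^n$, let
$\kappa_j$ be the volume of the $j$-dimensional unit ball, and let
$S_F=\Sp^{n-1}\cap F$. For $F\in G_{n,j}$ set
\[
    v_j(K,F)=\frac{\vol_j(P_FK)}{\kappa_j},\qquad
    \Lambda_j(K)=\frac1j\log\int_{G_{n,j}}v_j(K,F)^{-n}\,dF .
\]
If $r_K$ is the radius of $B_K$, then
$I_{j,-n}(K)^{1/j}=r_K^{-1}e^{-\Lambda_j(K)/n}$. So \eqref{eq:reverse} means
\begin{equation}\label{eq:Lambda}
        \Lambda_m(K)>\Lambda_k(K).
\end{equation}
This condition is open in the Hausdorff metric. By approximation, it is enough
to find origin-symmetric examples without any smoothness.

We use the following standard facts \cite{Schneider}. Urysohn's inequality
reads $v_j(K,F)\le(\int_{S_F}h_K)^j$. If $K$ is $C^2_+$, $j\ge2$ and
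$h=h_K|_{S_F}$, then
\begin{equation}\label{eq:volume}
        v_j(K,F)=\int_{S_F}h\det(\nabla^2h+h\,\mathrm{Id}).
\end{equation}
When $h=h(\theta_1)$ depends on one coordinate, the matrix in
\eqref{eq:volume} has the eigenvalue $h-\theta_1h'$ with multiplicity $j-2$,
and the further eigenvalue $h-\theta_1h'+(1-\theta_1^2)h''$. For an ellipsoid
$\cE$, affine invariance \cite{Grinberg} gives
\begin{equation}\label{eq:ellipsoid}
    \int_{G_{n,j}}v_j(\cE,F)^{-n}\,dF=\big(\vol_n(\cE)/\kappa_n\big)^{-j}.
\end{equation}
For $L=\frac12(K-K)$, the Brunn--Minkowski inequality gives
\begin{equation}\label{eq:BM}
        v_1(K,\R u)=h_L(u),\qquad v_j(K,F)\le v_j(L,F).
\end{equation}
For $j\ge2$, equality holds only if $P_FK$ is a translate of $P_FL$. Finally,
$T=|P_Fe_1|^2$ has the beta distribution with parameters $j/2$ and $(n-j)/2$,
and
\begin{equation}\label{eq:moments}
    \int_{G_{n,j}}T^r\,dF=\prod_{i=0}^{r-1}\frac{j+2i}{n+2i},\qquad
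    \int_{\Sp^{j-1}}\theta_1^{2r}=\prod_{i=0}^{r-1}\frac{1+2i}{j+2i}.
\end{equation}

For a function $\rho$ on $\T$ write $\rho_j=\int_\T\rho\,e^{-ij\psi}$. For
continuous $h$ on $\T$, let $h^*$ be the even continuous function that is
non-decreasing on $[0,\pi]$ and has the same distribution as $h$. The next
lemma is a form of the P\'olya--Szeg\H{o} principle with multiplicities, which
goes back to Duff \cite{Duff}.

\begin{lemma}\label{lem:rearr}
Let $h\in H^1(\T)$ be positive, and suppose that it takes its maximum and its
minimum alternately at $2\ell$ points of $\T$, where $\ell\ge1$. Then, for
every $N>0$,
\[
    \ell^2\int_\T\big((h^*)'\big)^2\le\int_\T(h')^2,\qquad
    \big|(h^{-N})_\ell\big|\le\big((h^*)^{-N}\big)_1 .
\]
\end{lemma}

\begin{proof}
The second claim is the Hardy--Littlewood inequality, since
$\cos(\ell\psi-\psi_0)$ is distributed like $\cos\psi$. For the first, let
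$0\le s<t\le\pi$ be such that $a=h^*(s)<b=h^*(t)$. The set $U=\{a<h<b\}$ has
length at most $2(t-s)$, and $\int_U|h'|\,d\psi\ge2\ell(b-a)$. By
Cauchy--Schwarz,
\[
        2\ell^2\,\frac{(h^*(t)-h^*(s))^2}{t-s}\le\int_U(h')^2\,d\psi .
\]
Sum over the intervals of a partition of $[0,\pi]$. The sets $U$ are disjoint,
and the supremum of $\sum(h^*(t)-h^*(s))^2/(t-s)$ over all partitions is the
Dirichlet integral of $h^*$ on $[0,\pi]$.
\end{proof}

\section{A third-variation formula}\label{sec:third}

Following \cite{CLW}, let $K_t$ have support function $1+tY$, where
\[
    Y(u)=u_1^4-\alpha u_1^2+\gamma,\qquad
    \alpha=\frac6{n+4},\qquad\gamma=\frac3{(n+2)(n+4)} .
\]
For small $|t|$ this is an origin-symmetric $C^2_+$ body. We take three
formulas from \cite[Sections 3--5]{CLW}. First,
\[
    -\Delta Y=4(n+2)Y,\qquad
    \|Y\|_2^2=\frac{24(n^2-1)}{n(n+2)^2(n+4)^2(n+6)} .
\]
Second, for $F\in G_{n,j}$ and $f=Y|_{S_F}$, the polynomial
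$v_j(K_t,F)=1+at+bt^2+ct^3+\cdots$ has
\begin{equation}\label{eq:ab}
    a=j\int_{S_F}f,\qquad b=\frac j2\int_{S_F}\big((j-1)f^2-|\nabla f|^2\big).
\end{equation}
Third,
\begin{equation}\label{eq:second}
    \log\frac{I_{m,-n}(K_t)^{1/m}}{I_{k,-n}(K_t)^{1/k}}
    =\frac{3(n+4)(k-m)\big((m+2)(k+2)-n-2\big)}{2(n-1)(m+2)(k+2)}\|Y\|_2^2\,t^2
     +O(t^3).
\end{equation}

\begin{proposition}\label{prop:third}
If $1\le m<k$ and $n+2=(m+2)(k+2)$, then
\[
    \log\frac{I_{m,-n}(K_t)^{1/m}}{I_{k,-n}(K_t)^{1/k}}
    =\frac{12(k-m)(m+1)(k+1)(n+4)(n-10)}{(n-1)(n+2)(n+8)(n+10)}\|Y\|_2^2\,t^3
     +O(t^4).
\]
\end{proposition}

\begin{proof}
Let $\E$ denote the average over $G_{n,j}$, and put $f_0=a/j$. Since $\E a=0$,
the coefficient of $t^3$ in $-\Lambda_j(K_t)/n$ is
\begin{equation}\label{eq:Cj}
    C_j=\frac1j\,\E c-(n+1)\,\E[f_0b]+\frac{(n+1)(n+2)}6\,\E[f_0a^2].
\end{equation}
By \eqref{eq:second}, it remains to compute $C_m-C_k$. Put $s=j+2$ and
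\[
    D=(n+2)(n+4)^2(n+8)(n+10),\quad P=7n^2+45n+74,\quad R=n^2-18n-64 .
\]

\emph{The last two terms of \eqref{eq:Cj}.} In a suitable coordinate on $S_F$
we have $f=T^2\theta_1^4-\alpha T\theta_1^2+\gamma$. By \eqref{eq:moments} and
\eqref{eq:ab}, $a=\frac3sT^2-\alpha T+j\gamma$. Modulo affine functions of $T$,
\begin{align*}
    a^2&\equiv\frac9{s^2}T^4-\frac{6\alpha}sT^3
        +\Big(\alpha^2+\frac{6j\gamma}s\Big)T^2,\\
    b&\equiv\frac{j-1}{2s}\Big(-\frac{135\,T^4}{(j+4)(j+6)}
        +\frac{18\alpha T^3}{j+4}+(6\gamma-\alpha^2)T^2\Big).
\end{align*}
Again by \eqref{eq:moments},
\[
    \E[f_0T^r]=\frac{12r(r-1)(n-j)(n-j+2)}
        {j(j+2)(n+2)(n+4)(n+2r)(n+2r+2)}\;\E T^r .
\]
This vanishes for $r=0,1$. For $r=2,3,4$ it equals, respectively,
\[
    \epsilon_j:=\frac{(n-j)(n-j+2)}{n^2-1}\|Y\|_2^2,\qquad
    \frac{3(j+4)}{n+8}\,\epsilon_j,\qquad
    \frac{6(j+4)(j+6)}{(n+8)(n+10)}\,\epsilon_j .
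\]
Substituting, we obtain
\begin{equation}\label{eq:two-terms}
    \E[f_0b]=-\frac{36\,\epsilon_j\,nP}{D}\cdot\frac{s-3}s,\qquad
    \E[f_0a^2]=\frac{72\,\epsilon_j}D
       \Big(R\,\frac{n+4-s}s+\frac{6(n+2)(n+4)^2}{s^2}\Big).
\end{equation}
For $j=1$ the second formula gives
$\tau:=\int Y^3=72n(n-2)(n+3)\|Y\|_2^2/D$.

\emph{The first term of \eqref{eq:Cj}.} Kubota's formula says that
$\E\,v_j(K_t,F)$ is the mixed volume $V(K_t[j],B[n-j])/\kappa_n$. Hence
$\E c=\binom j3\mathcal V$, where
\[
    \mathcal V=\frac1{(n-1)(n-2)}\int_{\Sp^{n-1}}Y\big((\tr A)^2-|A|^2\big),
    \qquad A=\nabla^2Y+Y\,\mathrm{Id}.
\]
With $\lambda=4(n+2)$ we have
\[
    (\tr A)^2-|A|^2=\big((n-1)(n-2)-2(n-2)\lambda+\lambda^2\big)Y^2-|\nabla^2Y|^2 .
\]
Integration by parts gives $\int Y|\nabla Y|^2=\lambda\tau/2$. Bochner's
formula $|\nabla^2Y|^2=\frac12\Delta|\nabla Y|^2+(\lambda-n+2)|\nabla Y|^2$
then gives $\int Y|\nabla^2Y|^2=2(n+2)(n+6)\tau$. Therefore
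\begin{equation}\label{eq:V}
    \mathcal V=\frac{P\tau}{(n-1)(n-2)}=\frac{72n(n+3)P}{(n-1)D}\|Y\|_2^2 .
\end{equation}

\emph{The difference.} Put $N=n+2$. By \eqref{eq:Cj}--\eqref{eq:V},
$C_j=\frac{12\|Y\|_2^2}{(n-1)D}\Psi(j+2)$, where
\begin{align*}
    \Psi(s)&=n(n+3)P\,(s-3)(s-4)\\
    &\quad+(N-s)(N+2-s)\Big(3nP\,\frac{s-3}s+NR\,\frac{n+4-s}s
        +\frac{6N^2(n+4)^2}{s^2}\Big).
\end{align*}
Write $\Psi(s)=\sum_{i=-2}^2d_is^i$. Then
\begin{align*}
    d_2&=n(n+6)P-NR,& d_{-2}/N^2&=6N(n+4)^3,\\
    d_1&=(3n+10)NR-n(13n+48)P,&
    d_{-1}/N&=N(n+4)^2(n^2-30n-100)-9n(n+4)P .
\end{align*}
Expanding these polynomials gives
\[
    d_2-d_{-2}/N^2=(n-10)(n+4)^3,\qquad
    d_1-d_{-1}/N=-(n+3)(n-10)(n+4)^3 .
\]
For $s_1=m+2$ and $s_2=k+2$ we have $s_1s_2=N$, so
\begin{align*}
    \Psi(s_1)-\Psi(s_2)&=(s_1-s_2)(s_1+s_2-n-3)(n-10)(n+4)^3\\
    &=(k-m)(m+1)(k+1)(n-10)(n+4)^3 .\qedhere
\end{align*}
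\end{proof}

\section{Two families in high dimension}\label{sec:families}

\subsection{An intersection of two ellipsoids}

Let $Q$ be a diagonal $n\times n$ matrix with entries $\pm1$ and $|\tr Q|\le1$.
Put $\varepsilon=n^{-1/4}$ and
\[
    \cE_s=\{z:\langle(\mathrm{Id}+sQ)z,z\rangle\le1\},\qquad
    K^{(n)}=\cE_\varepsilon\cap\cE_{-\varepsilon}
           =\bigcap_{|s|\le\varepsilon}\cE_s .
\]
We write $Q_F=P_FQ|_F$ for the compression of $Q$ to $F$.

\begin{proposition}\label{prop:two}
Fix $m\ge1$, and let $n\to\infty$ with $k/n\to\lambda\in(0,1)$. Then
\begin{align}
    \liminf\Lambda_m(K^{(n)})&\ge g_m:=\frac{\log2}{2m}
        +\frac{(m-1)(m+2)}{4m}\log\frac{m+2}{m+1},\label{eq:gm}\\
    \limsup\Lambda_k(K^{(n)})&\le\ell(\lambda):=\frac1{2\lambda}
        \log\frac{2-\lambda}{2-2\lambda}.\label{eq:ell}
\end{align}
\end{proposition}

\begin{proof}
Write $K=K^{(n)}$. Since $(\mathrm{Id}+sQ)^{-1}=(\mathrm{Id}-sQ)/(1-s^2)$, a
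unit vector $u$ with $t=\langle Qu,u\rangle$ satisfies
$h_{\cE_s}(u)^2=(1-st)/(1-s^2)$. If $|t|\le2\varepsilon$, the choice $s=t/2$
gives $h_K(u)\le1-t^2/8$. By Urysohn's inequality, every $F\in G_{n,m}$ with
$\|Q_F\|\le2\varepsilon$ satisfies
\[
    v_m(K,F)^{-n}\ge\exp\Big(\frac{nm}8\int_{S_F}\langle Qu,u\rangle^2\Big)
    =\exp\Big(\frac n2\cdot\frac{(\tr Q_F)^2+2\tr Q_F^2}{4(m+2)}\Big).
\]
Generate $F$ by an $n\times m$ Gaussian matrix $X$. In the orthonormal frame
$X(X^tX)^{-1/2}$, the central limit theorem shows that $\sqrt{n/2}\,Q_F$
converges in law to a symmetric matrix $M$ with density proportional to
$e^{-\tr M^2/2}$. In particular, $\|Q_F\|\le2\varepsilon$ with probability
tending to one. Write $M=Z\,\mathrm{Id}/\sqrt m+M_0$ with $M_0$ traceless. Then
$Z$ is standard normal, and $\tr M_0^2$ is an independent chi-squared variable
with $(m-1)(m+2)/2$ degrees of freedom. Fatou's lemma gives
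\[
    \liminf e^{m\Lambda_m(K)}\ge
    \E\exp\Big(\frac{Z^2}4+\frac{\tr M_0^2}{2(m+2)}\Big)=e^{mg_m},
\]
which is \eqref{eq:gm}.

To prove \eqref{eq:ell}, fix $\lambda'\in(\lambda,1)$, and call $F\in G_{n,k}$
\emph{good} if $\tr Q_F^2\le\lambda'k$. We claim that, uniformly over good $F$,
\begin{equation}\label{eq:Theta}
    v_k(K,F)\ge(\Theta-o(1))\min_{|s|\le\varepsilon}v_k(\cE_s,F),\qquad
    \Theta=\Big(\frac{2-2\lambda'}{2-\lambda'}\Big)^{1/2}.
\end{equation}
Let $\mu_1,\dots,\mu_k\in[-1,1]$ be the eigenvalues of $Q_F$. In an eigenbasis,
the squared gauge of $P_F\cE_s$ is $\sum\phi_i(s)x_i^2$, where
$\phi_i(s)=(1-s^2)/(1-s\mu_i)$. The form $\langle(\mathrm{Id}+sQ)z,z\rangle$ is
convex in $z$ and affine in $s$. By the minimax theorem, the squared gauge of
$P_FK$ is therefore $\max_{|s|\le\varepsilon}\sum\phi_i(s)x_i^2$.

Let $s_*$ attain the minimum in \eqref{eq:Theta}, so that it maximizes
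$\sum\log\phi_i$. Rescaling the coordinates, we get
\[
    \frac{v_k(K,F)}{v_k(\cE_{s_*},F)}=\int_{\Sp^{k-1}}\|\theta\|^{-k},\qquad
    \|\theta\|^2=\max_{|s|\le\varepsilon}
       \sum_i\frac{\phi_i(s)}{\phi_i(s_*)}\,\theta_i^2 .
\]
Put $c_i=\phi_i'(s_*)/\phi_i(s_*)=\mu_i+O(\varepsilon)$ and
$\bar c=\frac1k\sum c_i$. The choice of $s_*$ gives $(s-s_*)\bar c\le0$ for
$|s|\le\varepsilon$. Also $\phi_i=1+O(\varepsilon)$ and
$\phi_i''=-2(1-\mu_i^2)+O(\varepsilon)$. Hence, with an absolute constant $C$
and with
\[
    \xi=\sum(c_i-\bar c)\theta_i^2,\qquad
    \omega=1-\sum\mu_i^2\theta_i^2-C\varepsilon,
\]
Taylor's formula gives
$\|\theta\|^2\le\max_d(1+\xi d-\omega d^2)=1+\xi^2/(4\omega)$ whenever
$\omega>0$. On that event, $\|\theta\|^{-k}\ge e^{-k\xi^2/(8\omega)}$.

Take any sequence of good subspaces, and represent $\theta$ as a normalized
Gaussian vector. With probability tending to one,
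$\omega\ge1-\lambda'-o(1)$. Along a subsequence,
$\frac1k\sum(c_i-\bar c)^2\to\nu\le\lambda'$. As the $c_i$ are bounded,
$\sqrt k\,\xi$ then converges in law to $\sqrt{2\nu}\,Z$. Along this
subsequence,
\[
    \liminf\int_{\Sp^{k-1}}\|\theta\|^{-k}
    \ge\E\exp\Big(-\frac{\lambda'Z^2}{4(1-\lambda')}\Big)=\Theta .
\]
This proves \eqref{eq:Theta}.

By \eqref{eq:ellipsoid},
\[
    \int v_k(\cE_s,F)^{-n}\,dF=\det(\mathrm{Id}+sQ)^{k/2}\le e^{k\varepsilon/2}.
\]
Changing $s$ by at most $n^{-2}$ changes the integrand by a bounded factor.
Summing over a grid of mesh $n^{-2}$ gives
$\int\max_sv_k(\cE_s,F)^{-n}\,dF\le e^{o(n)}$. So the good subspaces contribute
at most $\Theta^{-n}e^{o(n)}$ to $\int v_k(K,F)^{-n}\,dF$.

Finally, the mean of $\frac1k\tr Q_F^2$ is $k/n+O(1/n)$. Its square root, viewed
as a function on $SO(n)$, is $2k^{-1/2}$-Lipschitz for the Hilbert--Schmidt
distance. An $l$-Lipschitz function on $SO(n)$ exceeds its mean by $\delta$
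with probability at most $e^{-cn\delta^2/l^2}$, where $c>0$ is absolute
\cite[Chapter 5]{Meckes}. So the subspaces that are not good have measure at
most $e^{-c'n^2}$, for some $c'>0$ independent of $n$. Since
$K\supset(1+\varepsilon)^{-1/2}B$, the integrand is always at most
$e^{o(n^2)}$, and their contribution tends to zero. Letting
$\lambda'\downarrow\lambda$ proves \eqref{eq:ell}.
\end{proof}

\subsection{A body of revolution}

Let $Z$ be standard normal. Call an even function $f\in C_c^\infty(\R)$
\emph{admissible} if $f''>-1$ and $\E f''(Z)=0$. Let $a_r$, $r\ge1$, be the
coefficients of $f''$ in the orthonormal Hermite basis, and put
\begin{equation}\label{eq:mu}
    \mu=\tfrac12\E[Z^2f''(Z)],\qquad
    \Gamma_1=\tfrac12\big(\mu-\log(1+\mu)\big),\qquad
    \Gamma_2=\frac12\sum_{r\ge1}\frac{a_r^2}{r+2}.
\end{equation}
For large $n$, the function $1+\frac1nf(\sqrt n\,u_1)$ is the support function
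of an origin-symmetric $C^2_+$ body $K_f\subset\R^n$. Indeed, the eigenvalues
listed after \eqref{eq:volume} are $1+O(1/n)$ and $1+(1-u_1^2)f''+O(1/n)$.

\begin{proposition}\label{prop:rev}
Let $f$ be admissible. If $m<k$, $m\to\infty$ and $mk/n$ stays bounded, then
\[
    \Lambda_m(K_f)-\Lambda_k(K_f)
    =\frac{k-m}{mk}\Big(\Gamma_1-\frac{mk}n\,\Gamma_2+o(1)\Big).
\]
\end{proposition}

\begin{proof}
For $j\in\{m,k\}$ put $x=1/j$ and $y=j/n$; both tend to zero. For
$F\in G_{n,j}$ write $T=y\rho^2$. The density of $\rho$ is proportional to
$e^{-jW}$, where
\[
    W(\rho;x,y)=-(1-x)\log\rho-\frac{1-y-2xy}{2y}\log(1-y\rho^2).
\]
We have $e^{-Cj}\le v_j(K_f,F)^{-n}\le e^{Cj}$, because
$|h_{K_f}-1|=O(1/n)$. The beta distribution also satisfies
$\E\rho^{2j}\le3^j$ and $\E\rho^{-j/2}\le C^j$. By Markov's inequality we may
therefore restrict $\rho$ to a sufficiently large fixed compact interval
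$J\subset(0,\infty)$, with relative error $O(e^{-j})$.

Put $U(w)=f(w)-wf'(w)$ and $z=\sqrt j\,\theta_1$. By \eqref{eq:volume},
\begin{equation}\label{eq:vj}
    v_j(K_f,F)=\int(1+xyf)(1+xyU)^{1/x-2}
       \big(1+xyU+y\rho^2(1-xz^2)f''\big)\,p_x(z)\,dz .
\end{equation}
Here $f,U,f''$ are evaluated at $\rho z$, and $p_x$ is the probability density
proportional to $(1-xz^2)_+^{(1/x-3)/2}$. By Stirling's series, $p_x(z)$ is
smooth up to $x=0$ for bounded $z$, and
\[
    p_x(z)=\frac{e^{-z^2/2}}{\sqrt{2\pi}}
       \Big(1-\frac x4(z^4-6z^2+3)+O(x^2)\Big).
\]
The factor in front of $p_x$ in \eqref{eq:vj} is smooth up to $x=y=0$. It
equals $1$ when $y=0$. It also equals $1$ when $z$ lies outside a fixed compact
set, uniformly in $\rho\in J$. Hence $\log v_j=yV(\rho;x,y)$, with $V$ smooth
on $J\times[0,\delta]^2$ for some $\delta>0$, and $v_j^{-n}=e^{-jV}$.

An integration by parts in \eqref{eq:vj} gives
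$V(\rho;x,0)=\int f(\rho z)p_x(z)\,dz$. At the point $(\rho;x,y)=(1;0,0)$,
Gaussian integration by parts then gives
\[
    \partial_\rho V=\E f''=0,\qquad \partial_\rho^2V=2\mu,\qquad
    \partial_xV=-\tfrac14\E[(Z^2-1)f'']=-\tfrac\mu2 .
\]
Moreover, $e^{yV(1;0,y)}=\E[e^{yU}(1+yf'')]$. So, at the same point,
\[
    \partial_yV=\tfrac12\Var U+\E[Uf'']
    =\tfrac12\Var(U+f'')-\tfrac12\Var f''=-\Gamma_2 .
\]
For the last equality, note that $U+f''=f+(f''-wf')$ has the Hermite
coefficient $-a_r\sqrt{(r+1)/(r+2)}$ in degree $r+2$.

At $x=y=0$ we have $W=\rho^2/2-\log\rho$ and
$\partial_\rho^2V=\E[Z^2f''(\rho Z)]>-1$. Thus $W$ and $V+W$ have positive
second derivatives on $J$, and both are minimal at $\rho=1$. For small $(x,y)$
they still have unique non-degenerate interior minima. Laplace's method, with
one correction term and uniformly in the parameters, gives
\[
    \Lambda_j(K_f)=\frac1j\log\frac{\int_Je^{-j(V+W)}\,d\rho}
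       {\int_Je^{-jW}\,d\rho}+O(e^{-j})=\Gamma(x,y)+O(j^{-3}),
\]
where
\[
    \Gamma=\min W-\min(V+W)
      -\frac x2\log\frac{\partial_\rho^2(V+W)}{\partial_\rho^2W}+x^2S(x,y).
\]
Here $S$ is smooth, and each second derivative is taken at the corresponding
minimizer. At the origin the two minimizers coincide and $\partial_\rho^2W=2$.
Hence
\[
    \partial_x\Gamma(0,0)=-\partial_xV-\tfrac12\log(1+\mu)=\Gamma_1,\qquad
    \partial_y\Gamma(0,0)=-\partial_yV=\Gamma_2 .
\]
Apply the mean value theorem to $\Gamma$ between $(1/m,m/n)$ and $(1/k,k/n)$.
The error $O(m^{-3})$ is negligible, since $\frac{k-m}{mk}\ge\frac1{m(m+1)}$.
\end{proof}

\begin{lemma}\label{lem:profile}
There is an admissible $f$ with $\Gamma_2<\frac{19}{20}\Gamma_1$.
\end{lemma}

\begin{proof}
The quantities in \eqref{eq:mu} depend only on $f''$, and they are continuous
in the Gaussian $L^2$ norm. Let $1+\varphi$ be the density of $N(0,1-\delta)$
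with respect to $N(0,1)$, where $0<\delta<1$. Then $\varphi>-1$,
$\E\varphi=0$ and $\E[(1+\varphi(Z))e^{tZ-t^2/2}]=e^{-\delta t^2/2}$. So, with
$\varphi$ in place of $f''$, we have $\mu=-\delta/2$ and
$a_{2i}^2=\binom{2i}i(\delta/2)^{2i}$, and the odd coefficients vanish. The
generating function of the Catalan numbers gives
$2\Gamma_2=(1+\sqrt{1-\delta^2})^{-1}-\frac12$. For $\delta=5/13$,
\[
    2\Gamma_2=0.02,\qquad 2\Gamma_1=\log\tfrac{26}{21}-\tfrac5{26}>0.0212,
\]
and the required strict inequality holds.

It remains to approximate $\varphi$. Multiply it by $1-\eta$, with $\eta>0$
small, and by a smooth even cutoff that equals $1$ on $[-r,r]$ and $0$ outside
$[-2r,2r]$. For large $r$ the Lebesgue integral of the result is negative and
of order $r$. Make this integral zero by adding an even non-negative bump of
height $O(r)$, supported in $2r\le|w|\le2r+1$. As $r\to\infty$, the resulting
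functions tend to $(1-\eta)\varphi$ in the Gaussian $L^2$ norm. Restore the
zero Gaussian mean by adding a multiple, which tends to zero, of a fixed even
$\zeta\in C_c^\infty$ with $\int_\R\zeta=0\ne\E\zeta(Z)$. For large $r$ we
obtain an even test function that exceeds $-1$ and has zero Lebesgue and
Gaussian integrals. It is the second derivative of an admissible $f$.
\end{proof}

\section{Proof of the counterexamples}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) For $n>(m+2)(k+2)-2$ we use \eqref{eq:second}; this is the theorem of
\cite{CLW}. If $n=(m+2)(k+2)-2$ and $(m,k)\ne(1,2)$, then $n>10$. By
Proposition \ref{prop:third}, the body $K_t$ satisfies \eqref{eq:reverse} for
all small $t<0$.

(ii) Suppose that there are infinitely many pairs $(m,k)$ for which no example
exists in some dimension $n\ge\frac{19}{20}(m+2)(k+2)$. By (i), these
dimensions satisfy $n\le(m+2)(k+2)$. Along a subsequence, either $m\to\infty$
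or $m$ is constant.

In the first case $mk/n\le\frac{20}{19}$. Proposition \ref{prop:rev} and Lemma
\ref{lem:profile} then give \eqref{eq:Lambda} for large $m$, a contradiction.

In the second case $k\to\infty$, and we may assume that $k/n\to\lambda$ with
$\frac1{m+2}\le\lambda\le\frac{20}{19(m+2)}$. By Proposition \ref{prop:two}, a
contradiction follows once we check that $\ell(\lambda)<g_m$. We have
\[
    \ell(\lambda)=\sum_{r\ge1}\frac{1-2^{-r}}{2r}\lambda^{r-1}
    \le\frac14+\frac3{16}\lambda+\frac7{48}\,\frac{\lambda^2}{1-\lambda},
    \qquad (m+2)\log\frac{m+2}{m+1}\ge1+\frac1{2(m+2)} .
\]
These bounds imply
\begin{align*}
    (m+2)\big(\ell(\lambda)-\tfrac14\big)&\le0.198+\frac{0.162}{m+0.94},\\
    (m+2)\big(g_m-\tfrac14\big)&\ge\frac{\log2}2-\frac18+\frac{\log2-5/8}m
       \ge0.221+\frac{0.068}m .
\end{align*}
The second numerical bound minus the first, multiplied by $m(m+0.94)$, equals
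$0.023m^2-0.07238m+0.06392$. This quadratic has negative discriminant, so it is
positive.
\end{proof}

\section{The first comparison up to dimension ten}\label{sec:ten}

This section contains the proof of Theorem \ref{thm:ten}.

\subsection{An inequality on the circle}

For real functions on $\T$ define
\[
    \cA(h)=\int_\T\big(h^2-16(h')^2\big),\qquad
    \cQ(\rho)=\frac1{70}\Big(69\rho_0^2+54|\rho_1|^2+\int_\T\rho^2\Big).
\]

\begin{proposition}\label{prop:circle}
Every positive $h\in H^1(\T)$ satisfies $\cA(h)\,\cQ(h^{-10})^{1/10}\le1$.
Equality holds only for constants.
\end{proposition}

\begin{proof}
\emph{Step 1: a monotone maximizer.} The functional is scale invariant and
equals $1$ on constants. If $\int_\T h^2=1$ and $\cA(h)>0$, then
$\int_\T(h')^2<1/16$. So $\max h-\min h\le\pi\int_\T|h'|\le\pi/4$, and
$h\ge1-\pi/4$. By weak compactness in $H^1$, the supremum is attained at a
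positive function.

Suppose that some maximizer $h$ is not constant. By Lemma \ref{lem:rearr} with
$\ell=1$, the function $h^*$ is also a non-constant maximizer. So we may assume
that $h$ is even and non-decreasing on $[0,\pi]$. Put $\rho=h^{-10}$. Its
Fourier coefficients are real, and $\rho_0\ge\rho_1>0$. The Euler--Lagrange
equation is
\[
    16h''+h=\frac{\cA(h)}{70\,\cQ(\rho)}
       \big(69\rho_0+54\rho_1\cos\psi+\rho\big)h^{-11}.
\]
Thus $h$ is smooth, and for some constants $\alpha>\beta>0$ and $\gamma>0$,
\begin{equation}\label{eq:EL}
    16h''+h=(\alpha+\beta\cos\psi)h^{-11}+\gamma h^{-21}.
\end{equation}

\emph{Step 2: $h'/\sin\psi$ is non-increasing on $(0,\pi)$.} The function
$y=h'$ is non-negative on $[0,\pi]$ and vanishes at the endpoints.
Differentiating \eqref{eq:EL} gives
\[
    16y''=-(1+W)y-\beta h^{-11}\sin\psi,\qquad
    W=11(\alpha+\beta\cos\psi)h^{-12}+21\gamma h^{-22}.
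\]
Here $W$ is positive and strictly decreasing on $[0,\pi]$. So $y$ is strictly
concave, and $y>0$ on $(0,\pi)$. Put $r=y/\sin\psi$ and
$z=r'\sin^2\psi=y'\sin\psi-y\cos\psi$. Then $z(0)=z(\pi)=0$ and
\[
    16z'=y\sin\psi\,\Big(15-W-\frac{\beta h^{-11}}r\Big).
\]
Suppose that $\{z>0\}\cap(0,\pi)$ is non-empty, and consider one of its
components. On that interval $r$ increases, so the last bracket is strictly
increasing. But $z$ vanishes at both ends of the interval, so $z'$ must be
positive at one point and negative at a later one. This is impossible. Hence
$z\le0$.

It follows that
\begin{equation}\label{eq:eta}
    -\rho'=\eta\sin\psi,\qquad\text{where $\eta=10h^{-11}r$ is positive and
    strictly decreasing on $(0,\pi)$.}
\end{equation}
Equivalently, $\rho$ is an increasing convex function of $x=\cos\psi$, with
derivative $\eta$.

\emph{Step 3: a variation of Pohozaev type.} Consider the variation
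\[
    \dot h=h'\sin\psi-\kappa h\cos\psi .
\]
Integration by parts gives
\[
    \tfrac12\dot\cA=\int_\T(h+16h'')\dot h
    =\big(7\kappa-\tfrac12\big)\int_\T h^2\cos\psi
      +(16\kappa-8)\int_\T(h')^2\cos\psi .
\]
Choose $\kappa=1/14$. By Step 2, $y(\psi)\ge y(\pi-\psi)$ on $[0,\pi/2]$, so
the last integral is non-negative. Thus
\begin{equation}\label{eq:Adot}
        \dot\cA\le0 .
\end{equation}
Next, $\dot\rho=\rho'\sin\psi+\frac57\rho\cos\psi$, and hence
\[
    \dot\rho_0=-\frac27\rho_1,\qquad
    \dot\rho_1=\frac5{14}\rho_0-\frac9{14}\rho_2,\qquad
    2\int_\T\rho\dot\rho=\frac37\int_\T\rho^2\cos\psi .
\]
Therefore
\begin{equation}\label{eq:Qdot}
    \frac{490}3\,\dot\cQ=\int_\T\rho^2\cos\psi-2\rho_0\rho_1-162\rho_1\rho_2 .
\end{equation}
We will show that $\dot\cQ<0$. Together with \eqref{eq:Adot} and $\cA(h)>0$,
this contradicts the fact that $h$ is a critical point.

\emph{Step 4: the sign of $\dot\cQ$.} For even $g$ write
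$\langle g\rangle=2\int_\T g\sin^2\psi$. This is an average with
$\langle x\rangle=0$. By \eqref{eq:eta} and integration by parts,
\[
    \langle\rho\rangle=\rho_0-\rho_2,\qquad\langle\eta\rangle=2\rho_1,\qquad
    \langle x\eta\rangle=2\rho_2,\qquad
    \langle\rho\eta\rangle=\int_\T\rho^2\cos\psi .
\]
Since $\eta$ is strictly increasing in $x$, we have $\rho_2>0$. Let
$M=\rho(0)-\langle\rho\rangle$, where $\rho(0)$ is the value at $\psi=0$. The
function $g=\rho-\langle\rho\rangle-Mx$ is convex in $x$, vanishes at $x=1$,
and has $\langle g\rangle=0$. So for some $x_0<1$ it is non-negative for
$x<x_0$ and non-positive for $x>x_0$. Hence
$\langle g\eta\rangle=\langle g\,(\eta-\eta|_{x=x_0})\rangle\le0$. This says
that
\[
    \int_\T\rho^2\cos\psi\le2\rho_1(\rho_0-\rho_2)+2M\rho_2 .
\]
By \eqref{eq:Qdot},
\begin{equation}\label{eq:QM}
        \frac{490}3\,\dot\cQ\le2\rho_2\,(M-82\rho_1).
\end{equation}

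It remains to bound $M$. By \eqref{eq:EL}, $16h''+h>0$. So $w=4y/h$ satisfies
$(\arctan w)'\ge-\frac14$, and $w(\pi)=0$. It follows that $y/h\le\frac14$ on
$[0,\pi]$. The concavity of $y$ gives $y'/y\ge-1/(\pi-\psi)$. Thus, on
$(0,\pi/2]$,
\[
    (\log|\rho'|)'=-11\frac yh+\frac{y'}y\ge-\frac{11}4-\frac2\pi>-4 .
\]
In particular, $\int_0^{1/4}|\rho'|\,d\psi\le e\int_{1/4}^{1/2}|\rho'|\,d\psi$.
By Jensen's inequality, $\langle\rho\rangle\ge\rho(\pi/2)$. Since
$\pi\rho_1=\int_0^\pi|\rho'|\sin\psi\,d\psi$, we conclude that
\[
    M\le\int_0^{\pi/2}|\rho'|\,d\psi
     \le(1+e)\int_{1/4}^{\pi/2}|\rho'|\,d\psi
     \le\frac{(1+e)\pi}{\sin(1/4)}\,\rho_1<48\rho_1 .
\]
Now \eqref{eq:QM} gives $\dot\cQ<0$. So every maximizer is constant.
\end{proof}

\subsection{The planar determinant inequality}

For an origin-symmetric convex body $L\subset\R^2$ and $q\ge0$, define
\[
    J_q(L)=\frac{\iint_{\Sp^1\times\Sp^1}|\det(u,v)|^q\,
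       h_L(u)^{-q-2}h_L(v)^{-q-2}}{\iint_{\Sp^1\times\Sp^1}|\det(u,v)|^q}.
\]
In polar coordinates, $J_q(L)$ is a constant multiple of
$\int_{L^\circ}\int_{L^\circ}|\det(x,y)|^q\,dx\,dy$. Hence
$J_q(L)\vol_2(L)^{q+2}$ is invariant under $GL(2)$.

\begin{theorem}\label{thm:planar}
If $0\le q\le8$, then
\[
        J_q(L)\le\big(\vol_2(L)/\pi\big)^{-q-2},
\]
with equality if and only if $L$ is an ellipse.
\end{theorem}

\begin{proof}
Put $N=q+2$ and $h(\psi)=h_L(\cos\frac\psi2,\sin\frac\psi2)$. This is a
Lipschitz function on $\T$, and $\vol_2(L)/\pi=\int_\T(h^2-4(h')^2)$.

Choose the linear position of $L$ that minimizes $\max h/\min h$. We claim that
$h$ then takes its maximum and its minimum alternately at four points. This is
the planar case of a criterion that goes back to Ader \cite{Ader}, and we
recall the proof. If the claim fails, the maximum set and the minimum set lie
in disjoint closed arcs. Then some $\xi=a+b\cos\psi+c\sin\psi$ is positive on
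the first set and negative on the second. For small $\delta>0$, the function
$(1+\delta\xi)^{1/2}$ is the support function of a centered ellipse, and
$h/(1+\delta\xi)^{1/2}$ has a smaller ratio of maximum to minimum than $h$.
Mapping this ellipse to the disk contradicts the choice of position.

Lemma \ref{lem:rearr} with $\ell=2$ now gives
\begin{equation}\label{eq:area}
        0<\vol_2(L)/\pi\le\cA(h^*).
\end{equation}

Let $\rho=h^{-N}$. Then $J_q(L)=\sum_{j\in\mathbb Z}\beta_j|\rho_j|^2$, where
the $\beta_j=\beta_{-j}$ are the normalized Fourier coefficients of
$|\sin(\psi/2)|^q$. They are given by
\[
    \beta_0=1,\qquad\beta_{j+1}=\frac{2j-q}{2j+2+q}\,\beta_j\quad(j\ge0).
\]
Clearly $\beta_1\le0$. Also
$\beta_2=\frac{q(q-2)}{(q+2)(q+4)}\le\frac25$, because $(3q+2)(q-8)\le0$. We
check that $\beta_j\le\frac1{70}$ for $j\ge3$. If $q\in[0,2]\cup[4,6]$, these
coefficients are non-positive. If $2\le q\le4$, then
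\[
    \beta_j\le\beta_3=\frac{q(q-2)(4-q)}{(q+2)(q+4)(q+6)}
       \le\frac1{q^2+12q+44}\le\frac1{72}.
\]
If $6\le q\le8$, then $\beta_3\le0$, and for $j\ge4$,
\[
    \beta_j\le\beta_4=\frac q{q+8}\cdot\frac{q-2}{q+6}\cdot\frac{q-4}{q+4}
       \cdot\frac{q-6}{q+2}\le\frac12\cdot\frac37\cdot\frac13\cdot\frac15
       =\frac1{70}.
\]
By Parseval's identity and Lemma \ref{lem:rearr},
\[
    J_q(L)\le\frac1{70}\Big(69\rho_0^2+54|\rho_2|^2+\int_\T\rho^2\Big)
    \le\cQ\big((h^*)^{-N}\big).
\]

The form $\cQ(g)$ is the integral of $g(\psi)g(\psi')$ against a probability
measure on $\T^2$. This measure has the positive density
$(69+54\cos(\psi-\psi'))/70$, together with mass $1/70$ on the diagonal. Since
$N\le10$, Jensen's inequality, Proposition \ref{prop:circle} and
\eqref{eq:area} give
\[
    \cQ\big((h^*)^{-N}\big)\le\cQ\big((h^*)^{-10}\big)^{N/10}
    \le\cA(h^*)^{-N}\le\big(\vol_2(L)/\pi\big)^{-N}.
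\]
Equality forces $h^*$, and hence $h$, to be constant. So $L$ is a disk in the
chosen position. Conversely, ellipses give equality by invariance.
\end{proof}

\subsection{Averaging over planes}

Let $N=-p\in[2,\min\{n,10\}]$, let $L=\frac12(K-K)$, and put $\rho=h_L^{-N}$ on
$\Sp^{n-1}$. By \eqref{eq:BM}, inequality \eqref{eq:first} is equivalent to
\begin{equation}\label{eq:target}
    \int_{G_{n,2}}v_2(K,F)^{-N}\,dF\ge\bar\rho^{\,2},\qquad
    \bar\rho=\int_{\Sp^{n-1}}\rho .
\end{equation}
By \eqref{eq:BM} and Theorem \ref{thm:planar},
\begin{equation}\label{eq:pointwise}
    v_2(K,F)^{-N}\ge v_2(L,F)^{-N}\ge J_{N-2}(P_FL)
    \qquad\text{for every }F\in G_{n,2}.
\end{equation}

Choose $F$ uniformly, and then choose $(u,v)\in S_F\times S_F$ with density
proportional to $|\det(u,v)|^{N-2}$. The law of $(u,v)$ is $O(n)$-invariant,
and the angle $\vartheta$ between $u$ and $v$ has density proportional to
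$\sin^{N-2}\vartheta$. For independent uniform unit vectors, that density is
proportional to $\sin^{n-2}\vartheta$. Therefore
\begin{equation}\label{eq:BP}
    \int_{G_{n,2}}J_{N-2}(P_FL)\,dF=\iint\rho(u)\rho(v)\,\mathcal K(u,v),\qquad
    \mathcal K=c\,\big(1-\langle u,v\rangle^2\big)^{-(n-N)/2},
\end{equation}
where $c$ is determined by $\iint\mathcal K=1$. For $N=n$ we have
$\mathcal K=1$, and \eqref{eq:BP} is the Blaschke--Petkantschin formula used in
\cite{CLW}.

In general $\mathcal K=\sum_{r\ge0}c_r\langle u,v\rangle^{2r}$ with $c_r\ge0$,
and every $c_r$ is positive if $N<n$. Integrating term by term, we get
\begin{equation}\label{eq:pd}
    \iint\rho(u)\rho(v)\,\mathcal K(u,v)=\bar\rho^{\,2}
    +\sum_{r\ge1}c_r\Big|\int_{\Sp^{n-1}}(\rho-\bar\rho)\,u^{\otimes2r}\Big|^2
    \ge\bar\rho^{\,2}.
\end{equation}
Together, \eqref{eq:pointwise}--\eqref{eq:pd} prove \eqref{eq:target}. The
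failure of the endpoint inequality for $n\ge11$ is contained in
\eqref{eq:second}.

\subsection{Equality cases}\label{sec:equality}

Balls give equality for every $p$, and ellipsoids give equality for $p=-n$ by
affine invariance. Conversely, assume equality in \eqref{eq:target}. All terms
of \eqref{eq:pointwise} are continuous in $F$, so they coincide for every $F$.
Thus $P_FL$ is an ellipse and $P_FK$ is a translate of it.

It follows that $h_L^2$ is a quadratic form on every plane. It therefore
satisfies the parallelogram law, and $L$ is an ellipsoid. Similarly, $h_K-h_L$
is linear on every plane, hence linear. So $K$ is a translate of $L$. If $N<n$,
equality in \eqref{eq:pd} also makes the even function $\rho-\bar\rho$
orthogonal to all even polynomials. Then $\rho$ is constant and $K$ is a ball.
This completes the proof of Theorem \ref{thm:ten}. \qed

\section{The first quermassintegral in codimension one and two}
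\label{sec:codim}

B\"or\"oczky, Patsalos and Saroglou \cite[Theorem 1.3]{BPS} proved Ball's
conjecture by showing the following. If $L\subset\R^k$ is an origin-symmetric
convex body whose matrix of second moments is scalar, then
\begin{equation}\label{eq:BPS}
    \int_L|x|^2\,dx\int_{L^\circ}|x|^2\,dx\le\Big(\int_{B_2^k}|x|^2\,dx\Big)^2 .
\end{equation}
The planar case of Ball's conjecture was used in \cite{CLW} for $n=4$. The full
statement gives endpoint cases in every dimension, by the same reduction.

\begin{proposition}
Let $k\ge2$ and $n\in\{k+1,k+2\}$. Then $I_{1,-n}(K)\ge I_{k,-n}(K)^{1/k}$ for
every convex body $K\subset\R^n$, with equality exactly for ellipsoids.
\end{proposition}

\begin{proof}
Put $q=n-k$. For origin-symmetric $L\subset\R^k$, let $J(L)$ be the mean of
$\prod_{i=1}^kh_L(u_i)^{-n}$ with respect to the probability measure on
$(\Sp^{k-1})^k$ whose density is proportional to $|\det(u_1,\dots,u_k)|^q$. We
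claim that
\begin{equation}\label{eq:kdim}
        J(L)\le\big(\vol_k(L)/\kappa_k\big)^{-n}.
\end{equation}
As in the plane, this inequality is invariant under $GL(k)$. So we may assume
that $L$ has volume $\kappa_k$ and scalar second moments. Then
$\int_L|x|^2\ge\int_{B_2^k}|x|^2$, with equality only for $L=B_2^k$. Now
\eqref{eq:BPS} gives $\int_{\Sp^{k-1}}h_L^{-k-2}\le1$. Since $n\le k+2$, the
function $\rho=h_L^{-n}$ satisfies $\int\rho\le1$, with equality only for
$L=B_2^k$.

If $q=2$, then $J(L)=\det(k\int\rho\,u\otimes u)\le(\int\rho)^k$ by the
arithmetic--geometric mean inequality. If $q=1$, then $J(L)$ is a constant
multiple of the volume of the zonoid with support function
$\int|\langle\cdot,u\rangle|\rho(u)$ \cite[Section 5.3]{Schneider}. Urysohn's
inequality, which is an equality for constant $\rho$, again gives
$J(L)\le(\int\rho)^k$. This proves \eqref{eq:kdim}, with equality only for
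ellipsoids.

Now let $L=\frac12(K-K)\subset\R^n$. By \eqref{eq:BM}, \eqref{eq:kdim} and the
Blaschke--Petkantschin formula \cite[Theorem 7.2.1]{SW},
\[
    \int_{G_{n,k}}v_k(K,F)^{-n}\,dF\ge\int_{G_{n,k}}J(P_FL)\,dF
    =\Big(\int_{\Sp^{n-1}}h_L^{-n}\Big)^k .
\]
This is $\Lambda_k(K)\ge\Lambda_1(K)$. Equality forces every $k$-dimensional
projection of $K$, and hence every planar one, to be an ellipsoid. We conclude
as in Section \ref{sec:equality}.
\end{proof}

\end{document}
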